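\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\mc}{\mathcal}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\vt}{\vartheta}

\title{The large rank limit of the Hitchin section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit of the solutions of Hitchin's equations along the Hitchin section, when the rank $n$ tends to infinity and the eigenvalues of the Higgs field are $O(n)$. The limit solves an obstacle problem for the Ricci flat Monge--Amp\`ere equation on the cotangent bundle of the surface. The obstacle is the potential of the limit of the spectral curves. The folded hyperk\"ahler metrics, which Hitchin proposed as Higgs bundles for $\mathsf{SU}(\infty)$, all arise in this way. One ingredient is a sharp Monge--Amp\`ere inequality for the resolvent of the Higgs field, valid for every harmonic bundle and independent of the rank.

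\medskip
\noindent{\sc R\'esum\'e}. Nous d\'eterminons la limite des solutions des \'equations de Hitchin le long de la section de Hitchin, lorsque le rang $n$ tend vers l'infini et que les valeurs propres du champ de Higgs sont en $O(n)$. Cette limite r\'esout un probl\`eme d'obstacle pour l'\'equation de Monge--Amp\`ere sur le fibr\'e cotangent de la surface. On obtient ainsi toutes les m\'etriques hyperk\"ahl\'eriennes pli\'ees propos\'ees par Hitchin comme fibr\'es de Higgs pour $\mathsf{SU}(\infty)$.
\end{abstract}

\maketitle

\section{Introduction}

Hermitian matrices of large size behave like functions on a sphere, and their commutators like Poisson brackets. Since the formal computations of Park \cite{Park} and Ward \cite{Ward}, Hitchin's equations for $\mathsf{SU}(n)$ have therefore been expected to turn into the self-dual Einstein equations as $n\to\infty$. Hitchin \cite{Hit16} brought this idea into higher Teichm\"uller theory. He conjectured that there is a Hitchin component for $\mathsf{SL}(\infty,\mathbb R)$ made of \emph{folded hyperk\"ahler metrics}, and Biquard \cite{Biq} constructed these metrics near the Fuchsian point. Labourie and Wentworth \cite{LW} showed that the first variation of the largest eigenvalue and the pressure metric have large $n$ limits along the Fuchsian locus. They asked how Hitchin's theory is tied to the one built from the Hitchin components of finite rank \cite{Lab}. In this paper we take the limit of the nonlinear equations, at any distance from the Fuchsian locus.

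Here is the setting. Let $X$ be a closed Riemann surface of genus at least two, with canonical bundle $K$ and hyperbolic metric $\sigma|\d z|^2$. Let $Y=\mathsf T^*X$, with coordinates $(z,w)$ for the covector $w\,\d z$, and put $\rho=|w|^2/\sigma$. Writing $\d A$ for Lebesgue measure on $\mathbb C$, the measure $\vol=\d A(z)\,\d A(w)$ is globally defined. A \emph{spectral polynomial} is
$$
P=w^n+q_2w^{n-2}+\dots+q_n\ ,\qquad q_j\in H^0(X,K^j)\ ,
$$
and its zero set in $Y$ is the \emph{spectral curve}. Multiplication by $w$ on $\mathbb C[w]/(P)$ defines a Higgs bundle $(E,\varphi)$ in the Hitchin section. We always equip $E$ with the harmonic metric of $(E,n\varphi)$. Each point of the Hitchin component $\mc H(X,n)$ is the monodromy of exactly one such $(E,n\varphi)$.

A \emph{potential} is a collection of local functions $u(z,w)$ such that $u-\log\sigma$ is a function on $Y$. Let $\mc L$ be the set of plurisubharmonic potentials which are pluriharmonic outside a compact set and satisfy $u=\log|w|^2+O(|w|^{-2})$ at infinity. For instance, $\frac1n\log|P|^2\in\mc L$. To a continuous $u\in\mc L$ we attach its Monge--Amp\`ere measure, and a probability measure on each fiber:
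$$
\MA(u)=\tfrac18(i\partial\bar\partial u)^2\ ,\qquad \mu_z=\tfrac1\pi\, u_{w\bar w}(z,\cdot)\,\d A\ .
$$
If $u$ is smooth, $\MA(u)=\det(u_{i\bar\jmath})\vol$. On an open set where this determinant is a positive constant, $i\partial\bar\partial u$ is a hyperk\"ahler metric.

\begin{theorem}{\sc [Obstacle problem]}\label{thm:obstacle}
For every $\vt\in\mc L$ there is a unique continuous $u\in\mc L$ such that
$$
u\geq\vt\ ,\qquad \MA(u)\leq 4\vol\ ,\qquad \MA(u)=4\vol\ \text{ on }\ \Omega:=\{u>\vt\}\ .
$$
The set $\Omega$ is open and bounded.
\end{theorem}

We say that spectral polynomials $P_n$ of degree $n$ \emph{converge to} $\vt$ if their spectral curves stay in a compact subset of $Y$ and $\vt_n:=\frac1n\log|P_n|^2\to\vt$ in $L^1_{\rm loc}$. The limit lies in $\mc L$, and every sequence with bounded spectral curves has a convergent subsequence. This is the scaling of \cite{LW}: the normalized Hitchin section used there sends fixed differentials to Higgs fields whose eigenvalues are $O(n)$. Our main result is the following.

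\begin{theorem}{\sc [Large $n$ limit]}\label{thm:main}
Let $P_n$ converge to $\vt$, and let $u$ be given by Theorem \ref{thm:obstacle}. Take norms and adjoints for the harmonic metric of $(E_n,n\varphi_n)$.
\begin{enumerate}
\item In $L^1_{\rm loc}(Y)$,
$$
\frac1n\log\big\|(w-\varphi_n)^{-1}\big\|^2\longrightarrow u-\vt\ .
$$
\item The operator norms of the $\varphi_n$ are uniformly bounded. For every polynomial $p$ in two noncommuting variables,
$$
\frac1n\tr p\big(\varphi_n(z),\varphi_n(z)^*\big)\longrightarrow\int p(w,\bar w)\,\d\mu_z(w)
$$
in $L^1_{\rm loc}$ of any chart of $X$.
\end{enumerate}
\end{theorem}

Thus the pseudospectrum of the Higgs field spreads away from the spectral curve until it fills a domain $\Omega$ on which the Ricci flat equation holds. In the limit, the Higgs field becomes the function $w$ and the normalized trace becomes integration over the fibers, as in Hitchin's proposal. Taking $p=\varphi^*\varphi$ gives the leading term, of order $n^3$, of the energy density of the harmonic map.

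Let us call a continuous $u\in\mc L$ a \emph{folded hyperk\"ahler potential} if $\MA(u)$ is the restriction of $4\vol$ to an open set. The metrics considered by Hitchin and Biquard are, after normalization, the smooth examples. For these the open set is a disk bundle, the sphere bundle is its double, and the fold is its boundary. We shall see that $u$ is a folded hyperk\"ahler potential whenever $i\partial\bar\partial\vt$ is supported on a set of measure zero. We can also say exactly which limits occur.

\begin{corollary}{\sc [All limits]}\label{cor:all}
The limits $u$ in Theorem \ref{thm:main} are precisely the continuous elements of $\mc L$ with $\MA(u)\leq4\vol$. In particular, every folded hyperk\"ahler potential is a limit of solutions of Hitchin's equations in the Hitchin section.
\end{corollary}

The upper bound in Theorem \ref{thm:main} comes from a differential inequality which holds for all harmonic bundles. It serves the purpose of Simpson's main estimate \cite{Sim90}, but the rank does not appear in it.

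\begin{theorem}{\sc [Resolvent inequality]}\label{thm:resolvent}
Let $t>0$, and let $(E,t\varphi)$ be a Higgs bundle with a harmonic metric on any Riemann surface. Let $s(z,w)$ be the least singular value of $w-\varphi(z)$. Off the spectral curve, $\psi=-\log s^2$ is plurisubharmonic and satisfies, in the viscosity sense,
$$
\det(\psi_{i\bar\jmath})\geq 4t^2\big(1-s^2|\psi_w|^2\big)^2\ .
$$
\end{theorem}

The lower bound is special to the Hitchin section. We obtain it by comparing the harmonic metric on polynomials of degree at most $n/2$ with a weighted $L^2$-norm.

Theorem \ref{thm:resolvent} also has a consequence on the dynamical side. Let $\mc K\subset Y$ be a smooth compact disk bundle whose fibers are bounded by curves of positive curvature. For $\gamma\in\pi_1(X)$, let $\ell_{\mc K}(\gamma)$ be the infimum of $\int\max_{w\in\mc K_{c(t)}}\big(-2\Re\langle w,\dot c\rangle\big)\d t$ over closed curves $c$ in the class of $\gamma$.

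\begin{theorem}{\sc [Numerical range and lengths]}\label{thm:range}
In the situation of Theorem \ref{thm:main}, suppose that a compact subset of the interior of $\mc K$ contains $\Omega$ and the spectral curves. Then for large $n$ and all $z$, the numerical range of $\varphi_n(z)$ is contained in $\mc K_z$. Consequently, the largest eigenvalue of the holonomy satisfies $\log\lambda_\gamma\leq n\,\ell_{\mc K}(\gamma)$ for all $\gamma$.
\end{theorem}

Two questions are left open. First, the solution $u$ is a weak one: we do not prove that it is smooth in $\Omega$, or that $\partial\Omega$ is regular. Second, we prove only an upper bound for $\lambda_\gamma$. One may expect $\frac1n\log\lambda_\gamma$ to converge to the Finsler length defined by the fold; compare \cite{Reid} for rays in rank three.

Earlier asymptotic results for Hitchin's equations, such as \cite{Moc}, fix the rank and let the Higgs field grow. For cyclic Higgs bundles, Miyatake \cite{Miy} has proposed replacing $\frac1n\log|q_n|^2$ by an arbitrary subharmonic weight. We know of no previous convergence theorem of the above kind away from the Fuchsian point, where the solution is explicit.

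Several ideas used here come from other subjects. The real analogue of our obstacle problem was studied by Savin \cite{Sav}. The relation between $\vt$ and $u$ resembles the one between zeros of orthogonal polynomials and droplets of random normal matrices (see \cite{EF}). Exponentially large resolvents are familiar for twisted Toeplitz matrices \cite{TC}. The comparison with $L^2$-norms is in the spirit of Donaldson's quantization \cite{Don01}. It relies on Berndtsson's curvature estimate \cite{Bern}, and was suggested by the Berger--Shaw inequality \cite{BS}.

\tableofcontents

\section{Preliminaries}

Section \ref{sec:higgs} contains what we need about the Hitchin section, and Section \ref{sec:pot} what we need from pluripotential theory. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The letter $C$ denotes constants independent of $n$ and of the point of $X$. Estimates in the fiber over a point $z$ are written in a coordinate for which $\sigma(z)=1$. Recall that $(\log\sigma)_{z\bar z}=\sigma/2$.

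\subsection{Higgs bundles}\label{sec:higgs}

\subsubsection{Harmonic metrics}
In a coordinate, write the curvature of a Hermitian holomorphic bundle as $\Theta\,\d z\wedge\d\bar z$, and the Higgs field as $t\varphi\,\d z$. The metric is harmonic if
\begin{equation}\label{eq:hitchin}
\Theta=t^2(\varphi^*\varphi-\varphi\varphi^*)\ .
\end{equation}
The associated flat connection is $\nabla+t(\varphi\,\d z+\varphi^*\d\bar z)$. A stable Higgs bundle of degree zero has a harmonic metric, unique up to scale \cite{Hit87,Sim88}. The Bochner formula gives
\begin{equation}\label{eq:bochner}
\big(\log\|\varphi\|_2^2\big)_{z\bar z}\geq t^2\,\|[\varphi^*,\varphi]\|_2^2\,\big/\,\|\varphi\|_2^2\ .
\end{equation}
We shall use that curvature decreases in holomorphic subbundles. We shall also use the convexity of Donaldson's functional \cite{Don85,Sim88} in the following form. If two metrics on a holomorphic bundle over $X$ satisfy $\langle\cdot,\cdot\rangle=\langle e^S\cdot,\cdot\rangle_0$ with $S$ self-adjoint, then
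\begin{equation}\label{eq:donaldson}
\int_X\tr(S\Theta_0)\,\d A\leq\int_X\tr(S\Theta)\,\d A\ .
\end{equation}

\subsubsection{The Hitchin section}
Fix a square root of $K$. The bundle $E=\bigoplus_{j=0}^{n-1}K^{(n-1)/2-j}$ is locally the space of polynomials $f=\sum f_jw^j$ of degree less than $n$, and $\varphi$ is multiplication by $w$ modulo $P$. This Higgs bundle is stable \cite{Hit92}. We normalize the harmonic metric $|\cdot|$ of $(E,n\varphi)$ so that the Gram determinant of $1,w,\dots,w^{n-1}$ is $1$.

Let $(f,g)$ be the coefficient of $w^{n-1}$ in the remainder of $fg$ modulo $P$. This is a holomorphic symmetric form of determinant $\pm1$, for which $\varphi$ is symmetric. By uniqueness of the harmonic metric, it identifies $E$ isometrically with $E^*$. Hence $(f,g)=\langle f,\tau g\rangle$ for an antiunitary involution $\tau$ with $\tau\varphi=\varphi^*\tau$. Lagrange interpolation gives
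\begin{equation}\label{eq:lagrange}
\big(f,(w-\varphi)^{-1}g\big)=\frac{(fg \bmod P)(w)}{P(w)}\ .
\end{equation}
Let $F_j$ be the subbundle of polynomials of degree less than $j$, and let $h_j$ be the least value of $|f|^2$ on monic polynomials of degree $j$. The annihilator of $F_j$ is $F_{n-j}$, and $(w^j,w^{n-1-j})=1$. Therefore
\begin{equation}\label{eq:dual}
h_j\,h_{n-1-j}=1\ ,\qquad h_j\leq\|\varphi\|^2h_{j-1}\ .
\end{equation}
At the Fuchsian point $P=w^n$ the monomials are orthogonal, and
\begin{equation}\label{eq:fuchsian}
n^2h_j/h_{j-1}=j(n-j)\sigma/4\ .
\end{equation}

The next estimate is due to Q.~Li \cite{Li}. We include its short proof.

\begin{lemma}\label{lem:li}
For every spectral polynomial, $h_0\leq(2e)^n$.
\end{lemma}

\begin{proof}
Let $D_j=\log(h_0\cdots h_{j-1})$, so that $D_0=D_n=0$. The component of $\varphi$ from $F_j$ to $F_j^\perp$ has rank one and squared norm $h_j/h_{j-1}$. Taking the trace of \eqref{eq:hitchin} over $F_j$, we get
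$$
-(D_j)_{z\bar z}\leq n^2\exp(D_{j+1}-2D_j+D_{j-1})\ ,
$$
with equality at the Fuchsian point. Let $\delta_j$ be the difference between $D_j$ and its Fuchsian value, a function on $X$. Suppose that $\delta_j(z)$ has a positive maximum over all $j$ and $z$. At such a point the inequality gives $\delta_{j+1}-2\delta_j+\delta_{j-1}\geq0$, so $\delta_{j-1}$ attains the same maximum. By induction this contradicts $\delta_0=0$. Hence $h_0$ is at most its Fuchsian value, which is $(2n)^{n-1}/(n-1)!$ by \eqref{eq:dual} and \eqref{eq:fuchsian}.
\end{proof}

\subsection{Potentials}\label{sec:pot}
Let $\overline Y=\mathbb P(K\oplus\mc O)$ and $u_0=\log(\sigma+|w|^2)$. The form $\theta=i\partial\bar\partial u_0$ extends to a smooth semipositive form on $\overline Y$, positive on $Y$. If $v$ is a plurisubharmonic potential and $v-u_0$ is bounded above, then $v-u_0$ extends to a $\theta$-plurisubharmonic function on $\overline Y$. We freely use the $L^1$-compactness of such functions, normalized by their supremum, and Hartogs' lemma (see \cite{GZ}).

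We call $v$ \emph{bounded} if $v-u_0$ is bounded. Then $\MA(v)$ is defined and has total mass $\pi^2|\chi(X)|/2$. For bounded $v$ and $v'$, the measure $\MA(\max(v,v'))$ equals $\MA(v)$ on $\{v>v'\}$, and is at least $\MA(v)$ on $\{v=v'\}$ \cite{GZ}.

For any plurisubharmonic $v$, let $D(v)$ be the determinant of the density of the absolutely continuous part of $(v_{i\bar\jmath})$. For a constant positive Hermitian matrix $a$ of determinant one, let $\Delta_a=\frac12\sum a^{i\bar\jmath}\partial_i\bar\partial_j$. We need three known facts. In them, $f\geq0$ is a bounded measurable function.

\begin{itemize}
\item[(P1)] We have $D(v)\geq f$ almost everywhere if and only if $\Delta_av\geq\sqrt f$ as distributions, for all $a$. For bounded $v$, this is equivalent to $\MA(v)\geq f\vol$ \cite{GLZ}. By Kato's inequality, $D(\max(v,v'))\geq D(v)$ almost everywhere on $\{v\geq v'\}$.
\item[(P2)] Two bounded potentials with the same Monge--Amp\`ere measure differ by a constant \cite{EGZ,BEGZ}.
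\item[(P3)] If $f$ has compact support and integral $\pi^2|\chi(X)|/2$, there is a bounded $u_f$ with $\MA(u_f)=f\vol$ and $\sup(u_f-u_0)=0$. When the support and the supremum of $f$ stay bounded, the $u_f$ form a relatively compact set for uniform convergence \cite{EGZ}. Moreover, $u_f$ is continuous on $Y$ \cite{DDG}.
\end{itemize}

\begin{lemma}{\sc [Comparison]}\label{lem:comparison}
Let $v\leq v'$ be bounded potentials with $\MA(v')\geq\MA(v)$ on $\{v'>v\}$. Then $v'-v$ is constant.
\end{lemma}

\begin{proof}
Since $v'=\max(v,v')$, the inequality between the measures also holds on $\{v=v'\}$. The total masses agree, so the measures agree, and (P2) applies.
\end{proof}

\section{The Obstacle Problem}

We prove Theorem \ref{thm:obstacle} with a parameter, which will be needed in Section \ref{sec:lower}, and then give examples.

\subsection{Existence and uniqueness}

\begin{proposition}\label{pro:lambda}
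For $4\leq\lambda\leq5$, Theorem \ref{thm:obstacle} holds with $\lambda$ in place of $4$. The solution $u^\lambda$ converges uniformly to $u=u^4$ as $\lambda\to4$.
\end{proposition}

\begin{proof}
Let $u$ and $u'$ be two solutions. On $\{u'>u\}$ we have $u'>\vt$, so $\MA(u')=\lambda\vol\geq\MA(u)$. By Lemma \ref{lem:comparison}, $\max(u,u')-u$ is constant, and it vanishes at infinity. This proves uniqueness.

We next build a barrier. Let $g$ be smooth and convex, with $g(t)=0$ for $t\leq-1$ and $g(t)=t$ for $t\geq1$. For large $R$, put
$$
\tilde u=\log(R\sigma)+g\big(\vt-\log(R\sigma)\big)\ .
$$
The argument of $g$ lies in $[-1,1]$ only where $R/3\leq\rho\leq3R$, and there $\vt$ is pluriharmonic. So $\tilde u$ is smooth and plurisubharmonic, $\tilde u\geq\vt$, and $\tilde u=\vt$ outside $\mc K_0=\{\rho\leq3R\}$. Furthermore,
$$
D(\tilde u)=\tfrac12(1-g')\,g''\,\sigma|\vt_w|^2\leq C/R\ .
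$$
Fix $R$ so large that $C/R\leq4$ and $4\vol(\mc K_0)>\pi^2|\chi(X)|/2$.

Let $\mc C$ be the set of functions $0\leq f\leq\lambda$ on $\mc K_0$ with integral $\pi^2|\chi(X)|/2$. It is convex and weak-$*$ compact. By (P2) and (P3), the map $f\mapsto u_f$ is continuous from $\mc C$ to the uniform topology. The fixed point theorem of Kakutani--Fan--Glicksberg then gives $f\in\mc C$ which maximizes $f'\mapsto\int(u_f-\vt)f'\vol$ on $\mc C$. Hence, for some constant $c$, the potential $u=u_f-c$ satisfies
$$
\MA(u)=\lambda\vol\ \text{ on }\ \mc K_0\cap\{u>\vt\}\ ,\qquad\MA(u)=0\ \text{ on }\ \{u<\vt\}\ .
$$
By Lemma \ref{lem:comparison}, $\max(u,\vt)-u$ is constant. It is zero, since otherwise $\MA(u)=0$. Likewise $\max(u,\tilde u)-\tilde u$ is constant. It is zero, since otherwise $\MA(u)$ would have mass $\lambda\vol(\mc K_0)$. So $\vt\leq u\leq\tilde u$. Thus $u\in\mc L$ is a solution and $\Omega\subset\mc K_0$. The set $\Omega$ is open because $\vt$ is upper semicontinuous.

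Finally, by (P3) the $u^\lambda$ form a relatively compact family. A uniform limit $u'$ as $\lambda\to4$ satisfies $\MA(u')\leq4\vol$, with equality on each open set $\{u'>\vt+\eta\}$, $\eta>0$. So $u'=u^4$.
\end{proof}

\subsection{Examples}

At the Fuchsian point, $\vt=\log|w|^2$. For a radial potential $u=\log\sigma+f(\log\rho)$ we have $D(u)=(1-f')f''/2\rho$. The solution is therefore given by
$$
f'=1-\sqrt{1-16\rho}\quad\text{on}\quad\Omega=\{\rho<1/16\}\ .
$$
This is the canonical folded metric of \cite{Hit16}. Here $\int|w|^2\d\mu_z=\sigma/24$, in agreement with the value $\frac1n\|\varphi_n\|_2^2=(1-n^{-2})\sigma/24$ given by \eqref{eq:fuchsian}. Also, $\ell_{\overline\Omega}$ is half the hyperbolic length, so Theorem \ref{thm:range} is asymptotically sharp in this case.

The following applies, for instance, to the powers of any fixed spectral polynomial.

\begin{proposition}
If the support of $i\partial\bar\partial\vt$ has measure zero, then $\MA(u)$ is the restriction of $4\vol$ to $\Omega$. In particular, $\vol(\Omega)=\pi^2|\chi(X)|/8$.
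\end{proposition}

\begin{proof}
Off this support, $u-\vt$ is nonnegative and subharmonic. Consider a density point of its zero set. By the mean value inequality, its supremum on the ball of radius $\eta$ is $o(1)$ times its supremum on the ball of radius $2\eta$. So it vanishes to infinite order there, and its Laplacian has density zero. Thus $D(u)=0$ almost everywhere outside $\Omega$, and we conclude by (P1).
\end{proof}

\section{The Resolvent of the Higgs Field}\label{sec:upper}

In this section we prove Theorem \ref{thm:resolvent}. We deduce from it the upper bound in Theorem \ref{thm:main}\,(1), and then Theorem \ref{thm:range}.

\subsection{Proof of Theorem \ref{thm:resolvent}}
Let $\psi$ now denote a $C^2$ function with $\psi\geq-\log s^2$ near a point $(z_0,w_0)$ off the spectral curve, and equality at that point. We must show that its complex Hessian $H$ at the point is semipositive and satisfies the stated inequality.

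At the point, let $A=w_0-\varphi$, and choose unit vectors with $Ay=sx$ and $A^*x=sy$. The numbers
$$
\alpha=|A^*y|^2-s^2\ ,\qquad\beta=|Ax|^2-s^2
$$
are nonnegative. Since $\Theta=t^2(A^*A-AA^*)$, we have $\langle\Theta x,x\rangle=t^2\beta$ and $\langle\Theta y,y\rangle=-t^2\alpha$.

Use a holomorphic frame in which the metric is $1-\Theta|z-z_0|^2+O(|z-z_0|^3)$, and restrict to a line $\zeta\mapsto(z_0+a\zeta,w_0+b\zeta)$. Along it,
$$
\psi=\psi(0)+2\Re(\psi'\zeta+\psi''\zeta^2)+H(a,b)|\zeta|^2+o(|\zeta|^2)\ .
$$
Put $\tilde A=e^{\psi'\zeta+\psi''\zeta^2}(w-\varphi)=A+\zeta B+O(\zeta^2)$. This matrix is holomorphic in $\zeta$, and $B$ is complex linear in $(a,b)$. With $s$ still denoting the value at the point, our hypothesis says that for all vectors $\xi$,
\begin{equation}\label{eq:touch}
|\tilde A\xi|^2\geq s^2\big(1-H(a,b)|\zeta|^2+o(|\zeta|^2)\big)|\xi|^2\ .
\end{equation}
For $\xi=y$, the first order term gives $\langle By,x\rangle=0$.

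Now take $\xi=y+\zeta\xi_1+\bar\zeta\xi_2$ in \eqref{eq:touch}, average over $\arg\zeta$, and compare the coefficients of $|\zeta|^2$. We obtain
\begin{align*}
s^2H(a,b)\geq{}&s^2t^2(\alpha+\beta)|a|^2+\Big(s^2|\xi_1|^2-|By+A\xi_1|^2\Big)\\
&+\Big(s^2|\xi_2|^2-|A\xi_2|^2-2s\Re\langle B\xi_2,x\rangle\Big)\ .
\end{align*}
For $c\in\mathbb C$, choose $\xi_1$ so that $By+A\xi_1=-cy$. Then $\langle\xi_1,A^*y\rangle=-c-\langle By,y\rangle$, so the first bracket is at least
$$
\frac{s^2}{\alpha+s^2}\,|c+\langle By,y\rangle|^2-|c|^2\ .
$$
The supremum of this expression over $c$ is $s^2|\langle By,y\rangle|^2/\alpha$. For $\xi_2\in\mathbb Cx$, the supremum of the second bracket is $s^2|\langle Bx,x\rangle|^2/\beta$. If a denominator vanishes, then so does the numerator, because $H$ is finite; we read the quotient as $0$.

It follows that $H\geq0$. Let $L(a,b)=\langle By,y\rangle+\langle Bx,x\rangle$. If $\alpha+\beta=0$, then $L=0$. Otherwise the Cauchy--Schwarz inequality gives
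$$
H(a,b)\geq t^2(\alpha+\beta)|a|^2+\frac{|L(a,b)|^2}{\alpha+\beta}\ .
$$
In both cases $\det H\geq t^2|L(0,1)|^2$.

For $(a,b)=(0,1)$ we have $B=1+\psi_wA$, and $\langle By,x\rangle=0$ reads $\langle y,x\rangle=-s\psi_w$. Since $\langle Ay,y\rangle=\langle Ax,x\rangle=s\langle x,y\rangle$, we find $L(0,1)=2(1-s^2|\psi_w|^2)$. This completes the proof. \qed

\medskip
A direct computation shows that equality holds everywhere for the Fuchsian Higgs bundle of rank two.

\subsection{The upper bound}
From now on $P_n$ converges to $\vt$, and $u$ is the solution of the obstacle problem. Let $s_n$ be the least singular value of $w-\varphi_n$, and put
$$
v_n=\vt_n+\frac1n\log^+\frac{\sigma}{s_n^2}=\max\Big(\vt_n,\ \frac1n\log\big(\sigma\|\adj(w-\varphi_n)\|^2\big)\Big)\ .
$$
The adjugate never vanishes, because $\varphi_n$ has a cyclic vector. So $v_n$ is continuous. It is plurisubharmonic by Theorem \ref{thm:resolvent}, and equals $\vt_n$ near infinity.

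\begin{lemma}\label{lem:sub}
Suppose that, along a subsequence, constants $c_n$ tend to $c\in[0,\infty]$ and $v_n-c_n$ tends to a plurisubharmonic potential $v$ in $L^1_{\rm loc}$. Then $D(v)\geq4$ almost everywhere on $\{v>\vt-c\}$.
\end{lemma}

\begin{proof}
Work in a chart, fix $a$, and let $\psi=-\log s_n^2$. By Theorem \ref{thm:resolvent} and the inequality of means,
$$
\Delta_a\psi\geq2n\big(1-e^{-\psi}|\psi_w|^2\big)
$$
in the viscosity sense, off the spectral curve. Choose $\Lambda=C_an$ so that $\frac\Lambda2\sum a^{i\bar\jmath}\xi_i\bar\xi_j\geq2n|\xi_w|^2$ for every covector $\xi$. Let $g(t)=t+\Lambda e^{-t}$ for $t\geq\log\Lambda$, and extend $g$ by a constant for $t\leq\log\Lambda$. The term in $g''$ absorbs the gradient term, so
$$
\Delta_a\Big(\vt_n+\frac1n\,g(\psi)\Big)\geq2\,(1-\Lambda s_n^2)_+\ .
$$
This is a linear inequality with constant coefficients and continuous right hand side, so it also holds for distributions. It extends across the spectral curve, which is polar, because the function in brackets is locally bounded.

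That function differs from $v_n$ by $O(\log n/n)$. After passing to a further subsequence, $s_n$ decays exponentially at almost every point of $\{v>\vt-c\}$. Fatou's lemma and (P1) give the result.
\end{proof}

\begin{proposition}\label{pro:upper}
We have $\sup_Y(v_n-u)\to0$. Every limit $v$ of a subsequence of $v_n$ satisfies $\vt\leq v\leq u$, and $D(v)\geq4$ almost everywhere on $\{v>\vt\}$.
\end{proposition}

\begin{proof}
The numbers $c_n=\sup(v_n-u)$ are finite and nonnegative. Suppose that a subsequence tends to $c\in(0,\infty]$. We may assume that $v_n-c_n$ converges to some $v$, and $\sup(v-u)=0$ by Hartogs' lemma on $\overline Y$. Choose $0<c'<c$. By Lemma \ref{lem:sub} and (P1),
$$
\MA\big(\max(v,u-c')\big)\geq4\vol\geq\MA(u)\quad\text{on}\quad\{v>u-c'\}\ .
$$
By Lemma \ref{lem:comparison}, $\max(v,u-c')-u$ is constant, and hence $v=u$. But then $\MA(u)\geq4\vol$ on all of $Y$, which has infinite volume. This proves the first assertion. The second follows from it and from Lemma \ref{lem:sub} with $c_n=0$.
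\end{proof}

\subsection{Proof of Theorem \ref{thm:range}}
Since we may first shrink $\mc K$ slightly, it suffices to show that for each small $\epsilon>0$ the numerical range eventually lies within distance $3\epsilon$ of $\mc K_z$. Let $d$ be the distance to $\mc K$ in the fibers, for the norm $\sqrt\rho$. Near $\partial\mc K$ we have $u=\vt$, and the pluriharmonic functions $\vt_n$ converge uniformly. By Proposition \ref{pro:upper},
\begin{equation}\label{eq:boundary}
s_n\geq e^{-o(n)}\quad\text{on}\quad\partial\mc K\ .
\end{equation}

We compare $s_n/\sqrt\sigma$ with a function $g(d)$. Fix a smooth $G>0$ with $0<G'\leq1/2$, equal to $t/2$ for $t\geq1$ and to a multiple of $\exp(-|t|^{3/2})$ for $t\leq-1$. Put $\delta=Mn^{-2/3}$, with $M$ to be chosen, and
$$
g(d)=\delta\,G\big((d-\epsilon)/\delta\big)\quad\text{for}\quad0\leq d\leq2\epsilon\ .
$$
For $d\geq2\epsilon$, let $g$ be a smooth continuation of $(d-\epsilon)/2$, independent of $n$, with $0<g'<1$ and $g(d)=d-3\epsilon+\epsilon/d$ for large $d$. We claim that $\psi=-\log\big(\sigma g(d)^2\big)$ satisfies, for large $n$,
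\begin{equation}\label{eq:barrier}
\det(\psi_{i\bar\jmath})<4n^2(1-g'^2)^2\ .
\end{equation}

Suppose first that $d\leq2\epsilon$, and let $l=\log g$. The term containing $l''$ in the Hessian has rank one. So
$$
|\det(\psi_{i\bar\jmath})|\leq C(1+|l'|)(1+|l'|+|l''|)\leq C\delta^{-3}=Cn^2/M^3\ ,
$$
and \eqref{eq:barrier} holds if $M$ is large. On any bounded part of $\{d\geq2\epsilon\}$ the claim is clear. Near infinity, $\psi+\log|w|^2$ is a smooth function of $(z,\arg w,1/|w|)$ which vanishes for $1/|w|=0$. Thus $\det(\psi_{i\bar\jmath})=O(|w|^{-4})$, whereas $1-g'=\epsilon/d^2$. The claim follows.

The ratio $s_n/(\sqrt\sigma\,g(d))$ tends to $1$ at infinity. It exceeds $1$ on $\partial\mc K$, by \eqref{eq:boundary} and because $g(0)$ is exponentially small in $n$. Suppose that it had a minimum $c<1$ outside $\mc K$. Then $\psi-\log c^2$ would touch $-\log s_n^2$ from above, at a point where $s_n^2|\psi_w|^2=c^2g'^2$. By Theorem \ref{thm:resolvent}, this contradicts \eqref{eq:barrier}.

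Hence $s_n\geq d-3\epsilon$ for large $|w|$. On the other hand, as $w=|w|e^{i\omega}$ tends to infinity,
$$
s_n=|w|-\max_{|\xi|=1}\Re\big(e^{-i\omega}\langle\varphi_n\xi,\xi\rangle\big)+o(1)\ ,\qquad d=|w|-\max_{w'\in\mc K_z}\Re(e^{-i\omega}w')+o(1)\ .
$$
This proves the assertion about the numerical range. The bound on $\lambda_\gamma$ follows, since a flat section $\xi$ along a curve $c$ satisfies $\frac{\d}{\d t}\log|\xi|=-2n\Re\langle\varphi_n(\dot c)\xi,\xi\rangle/|\xi|^2$. \qed

\medskip
The operator norm is at most twice the numerical radius. Taking for $\mc K$ a large round disk bundle, we get
\begin{equation}\label{eq:norm}
\|\varphi_n\|\leq C\ .
\end{equation}

\section{Polynomials of Half Degree and the Lower Bound}\label{sec:lower}

This section completes the proof of Theorem \ref{thm:main}\,(1). Fix $r$, larger than the constant in \eqref{eq:norm}, so that the interior of $\mc D=\{\rho\leq r^2\}$ contains the set $\mc K_0$ of Proposition \ref{pro:lambda}. Put $\kappa=r^2\log r^2-r^2$. We shall use the formula
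\begin{equation}\label{eq:disk}
\Gamma(\zeta):=\frac1\pi\int_{|w|<r}\log|w-\zeta|^2\,\d A(w)=\begin{cases}\kappa+|\zeta|^2&\text{if }|\zeta|\leq r\ ,\\ r^2\log|\zeta|^2&\text{if }|\zeta|\geq r\ .\end{cases}
\end{equation}

\subsection{Outline of the argument}
In Hitchin's picture, the polynomials of degree at most $n/2$ correspond to one hemisphere of the sphere bundle. We compare the harmonic metric on them with an $L^2$-norm, by means of \eqref{eq:donaldson}. The curvature of the $L^2$-norm produces a Monge--Amp\`ere measure. The curvature of the harmonic metric is bounded above by a commutator, and this commutator produces $4\vol$. The result is an integral inequality. It cannot hold if a limit of $v_n$ lies somewhere below $u^\lambda$ with $\lambda>4$.

\subsection{The Christoffel function}
We drop the index $n$ when no confusion can arise. Let $k=\lfloor n/2\rfloor$ and $m=k+2$. Let $F=F_{k+1}$ and $F'=F_k$, and let $W:F'\to F$ be multiplication by $w$. Define a metric $N$ on $F$ by
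$$
N(f)^2=\begin{cases}|f|^2&\text{if $n$ is odd,}\\ |f|^2+\sqrt\sigma\,|f_k|^2&\text{if $n$ is even.}\end{cases}
$$
Adjoints and norms of operators on $F$ refer to $N$ unless otherwise stated. Let
$$
B(w)=\sup_{f\in F\smallsetminus\{0\}}\frac{|f(w)|^2}{N(f)^2}\ .
$$

\begin{lemma}\label{lem:F}
The following hold.
\begin{enumerate}
\item $\|W\|\leq C$. The least value of $N^2$ on monic polynomials of degree $k$ lies in $[1,C]$.
\item There is a self-adjoint endomorphism $M$ of $F$, with $\|M\|\leq C$, such that the curvature of $N$ is at most $n^2M$, and $\langle Mf,f\rangle\leq N(Wf)^2-N(W^*f)^2$ for $f\in F'$.
\item $e^{n\vt_n/2}/(|w|+C)\leq B\leq e^{nv_n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n$ is odd, then $h_k=1$ by \eqref{eq:dual}. If $n$ is even, then $h_k=1/h_{k-1}\leq\|\varphi\|$, and so $|f_{k-1}|^2\leq\|\varphi\|\,|f|^2$ for $f\in F'$. Now (1) follows from \eqref{eq:norm}.

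Let $\hat E=E$ for odd $n$, and $\hat E=E\oplus K^{-1/2}$ for even $n$. Then $F$ is an isometric holomorphic subbundle of $\hat E$, through $f\mapsto(f,f_k)$ in the even case. The bundle $K^{-1/2}$ has negative curvature, and $W^*f$ is the projection of $\varphi^*f$ to $F'$ when $f\in F'$. So (2) holds with $\langle Mf,f\rangle=|\varphi f|^2-|\varphi^*f|^2$.

For (3), we may assume that $P(w)\neq0$. Let $T=(w-\varphi)^{-1}$. In the even case, extend $T$ by the identity and $\tau$ by complex conjugation on the second summand. By \eqref{eq:lagrange}, for $f,g\in F$,
$$
\langle Tf,\tau g\rangle=f(w)g(w)/P(w)\ .
$$
This bilinear form on $F$ has norm $B/|P|$. Its norm is at most $\|T\|\leq\max(1,1/s_n)$, which gives the upper bound. Since $\dim F=k+1$ and $\dim\hat E=2k+1$, the spaces $TF$ and $\tau F$ meet nontrivially. So the norm is at least the least singular value of $T$, which gives the lower bound.
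\end{proof}

The next lemma is a rectangular version of Schur's inequality between the eigenvalues and the Hilbert--Schmidt norm of a matrix.

\begin{lemma}\label{lem:schur}
The quantity
$$
\delta_n:=\|W\|_2^2+k\kappa-\frac1\pi\int_{|w|<r}\log B\,\d A
$$
satisfies $\delta_n\geq-C\log n$.
\end{lemma}

\begin{proof}
Let $p\in F$ be a unit vector orthogonal to $F'$. Let $g$ be uniformly distributed on the unit sphere of $F$, and put $\xi=\langle g,p\rangle$. Then $\mathbb E\log|g(w)|^2\geq\log B(w)-C\log n$ and $\mathbb E\log|\xi|\geq-C\log n$.

The roots $\zeta_1,\dots,\zeta_k$ of $g$ are the eigenvalues of the endomorphism
$$
W_g:f\longmapsto Wf-\xi^{-1}\langle Wf,p\rangle\,g
$$
of $F'$. It differs from $W$ by an operator of rank one. So its singular values, in decreasing order, satisfy $s_1(W_g)\leq C/|\xi|$ and $s_{i+1}(W_g)\leq s_i(W)$. The function $\Gamma(\zeta)$ is increasing and convex in $\log|\zeta|$, and is at most $\kappa+|\zeta|^2$. By Weyl's majorant theorem \cite[II.3.6]{Bha},
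$$
\sum_i\Gamma(\zeta_i)\leq\sum_i\Gamma\big(s_i(W_g)\big)\leq k\kappa+\|W\|_2^2+C\big(1-\log|\xi|\big)\ .
$$
The leading coefficient of $g$ has modulus at most $1$, by Lemma \ref{lem:F}\,(1). So the left hand side is at least $\frac1\pi\int_{|w|<r}\log|g|^2\d A$. It remains to take expectations.
\end{proof}

\subsection{The model metric}
Pass to a subsequence along which $v_n$ converges to some $v$. Put $b_n=\frac1m\log B$. By Lemma \ref{lem:F}\,(3), $b_n$ lies between two sequences which converge in $L^1(\mc D)$. We may thus assume that $b_n$ converges weakly in $L^1(\mc D)$ to some $b$, and
\begin{equation}\label{eq:b}
\vt\leq b\leq v\leq u\ .
\end{equation}
Fix $\lambda\in(4,5]$ and let $V=\max(v,u^\lambda)$. This is a bounded potential, equal to $\vt$ outside $\mc K_0$. By Proposition \ref{pro:upper} and (P1), almost everywhere,
\begin{equation}\label{eq:V}
D(V)\geq4\ \text{ on }\{V>\vt\}\ ,\qquad D(V)\geq\lambda\ \text{ on }\{u^\lambda>v\}\ .
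\end{equation}

The following regularization is carried out in Appendix \ref{app:reg}. For the rest of this section the constants $C$ are also independent of $\epsilon$, while terms $o(\cdot)$ refer to $n\to\infty$ with $\epsilon$ fixed.

\begin{lemma}\label{lem:reg}
For small $\epsilon>0$ there is a smooth potential $U=U_\epsilon$ such that:
\begin{enumerate}
\item $V+\epsilon/2\leq U\leq u_0+C$, and $U^\sharp:=U+C\epsilon\log\sigma$ is plurisubharmonic in each chart;
\item $U_{w\bar w}>0$ in the interior of $\mc D$, and $U_{w\bar w}=0$ elsewhere;
\item $U-u_0$ extends smoothly to $\overline Y$, with values in $[0,C\epsilon]$ at infinity;
\item as $\epsilon\to0$, almost everywhere, $U\to V$ and $\liminf D(U^\sharp)\geq D(V)$.
\end{enumerate}
\end{lemma}

Let $\psi=(m-1)U+u_0$. The entire functions which are square integrable for $e^{-\psi}\d A(w)$ are exactly the elements of $F$. Define a second metric on $F$ by
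$$
N_0(f)^2=\sigma^{m-(n+1)/2}\int|f|^2e^{-\psi}\,\d A(w)\ .
$$
The power of $\sigma$, which is $1$ or $3/2$, makes this independent of the coordinate. We mark the quantities attached to $N_0$ by an index $0$. Let $S$ be defined by $N(f)^2=\langle e^Sf,f\rangle_0$. It is self-adjoint for both metrics.

\begin{lemma}\label{lem:model}
For large $n$, uniformly on $X$:
\begin{enumerate}
\item $0\leq S\leq Cn$;
\item $B_0e^{-\psi}/m\to U_{w\bar w}/\pi$, locally uniformly in the interior of $\mc D$;
\item $\displaystyle\langle\Theta_0f,f\rangle_0\geq(m-1)\int_{|w|<r}\frac{D(U^\sharp)}{U_{w\bar w}}\,|f|^2e^{-\psi}\d A-C\epsilon n\,N_0(f)^2$;
\item $\displaystyle\|W\|_{2,0}^2\leq\frac m\pi\int_{|w|<r}U\,\d A-k\kappa+o(n)$;
\item every monic $f$ of degree $k$ satisfies $N_0(f)^2\geq e^{-C\epsilon n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hartogs' lemma, $v_n\leq U-\epsilon/4$ for large $n$. Since $m-n/2\geq3/2$, Lemma \ref{lem:F}\,(3) gives $\int Be^{-\psi}\d A\to0$. Hence $N_0\leq N$, that is, $S\geq0$. Conversely, $N(w^j)\leq C^n$ by Lemmas \ref{lem:li} and \ref{lem:F}\,(1), and $|f_j|\leq C^nN_0(f)$ because $U\leq u_0+C$. This proves (1).

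Assertion (2) is the first term of the asymptotics of the Bergman kernel of a smooth subharmonic weight, on the set where its Laplacian is positive (see \cite{Berman}).

Berndtsson's estimate \cite{Bern} states that the curvature of the metric $\int|f|^2e^{-\psi}\d A$, evaluated on $f$, is at least $\int c(\psi)|f|^2e^{-\psi}\d A$, where $c(\psi)=\psi_{z\bar z}-|\psi_{z\bar w}|^2/\psi_{w\bar w}$. Now $c(\psi)$ is the minimum of the complex Hessian of $\psi$ on the vectors $\partial_z+\eta\,\partial_w$. Since $U^\sharp$ and $u_0$ are plurisubharmonic, (3) follows.

For (4), note that $\int B_0e^{-\psi}\d A=m-1$ and $\int U_{w\bar w}\d A=\pi$. So the convergence in (2) also holds in $L^1$ of each fiber. If $f\in F'$, the function $|w|^4|f|^2e^{-(m-1)U}$ is subharmonic and bounded on $|w|>r$, so its circular means decrease. Consequently,
$$
\int_{|w|>r}|w|^2|f|^2e^{-\psi}\d A\leq C\int_{|w|>r}|f|^2e^{-\psi}\d A\ .
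$$
Summing over an orthonormal basis of $F'$, we obtain $\|W\|_{2,0}^2\leq\frac m\pi\int|w|^2U_{w\bar w}\d A+o(n)$. In each fiber, $U$ is the logarithmic potential of $\frac1\pi U_{w\bar w}\d A$ plus a nonnegative constant. So (4) follows from \eqref{eq:disk}.

Finally, if $f$ is monic of degree $k$, then $|w|^2|f|^2e^{-(m-1)U}$ is subharmonic on $|w|>r$, and its value at infinity is at least $e^{-C\epsilon n}$. So are its circular means, and (5) follows.
\end{proof}

\subsection{Comparison of the two metrics}

\begin{proposition}\label{pro:key}
We have
$$
\int_{\mc D}(U-b)\big(D(U^\sharp)-4\big)\vol+\limsup_{n\to\infty}\frac{4\pi}m\int_X\delta_n\,\d A\leq C\sqrt\epsilon\ .
$$
\end{proposition}

\begin{proof}
We estimate the two sides of \eqref{eq:donaldson} for the metrics $N_0$ and $N$.

\smallskip
\noindent\emph{The model side.}
Let $e_w$ be the reproducing kernel of $N_0$ at $w$, normalized to have length one. Then $B(w)=B_0(w)\langle e^{-S}e_w,e_w\rangle_0$. By Jensen's inequality,
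$$
\langle Se_w,e_w\rangle_0\geq\log(B_0/B)\geq0\ .
$$
Apply Lemma \ref{lem:model}\,(3) to an eigenbasis of $S$. Since $S\geq0$ and $\tr S\leq Cn^2$,
$$
\tr(S\Theta_0)\geq(m-1)\int_{|w|<r}\frac{D(U^\sharp)}{U_{w\bar w}}\,\log\frac{B_0}B\;B_0e^{-\psi}\,\d A-C\epsilon n^3\ .
$$
The integrand is nonnegative. Using Lemma \ref{lem:model}\,(2) on compact subsets of the interior of $\mc D$, we get
\begin{equation}\label{eq:left}
\liminf_{n\to\infty}\frac\pi{m^3}\int_X\tr(S\Theta_0)\,\d A\geq\int_{\mc D}(U-b)\,D(U^\sharp)\vol-C\epsilon\ .
\end{equation}

\smallskip
\noindent\emph{The harmonic side.}
Let $\Pi$ be the $N$-orthogonal projection to $F'$, and $p$ a unit vector in its kernel. Let $S'$ be the analogue of $S$ for the restrictions of the two metrics to $F'$, so that $e^{-S'}=\Pi e^{-S}\Pi$ on $F'$. The logarithm is operator concave, so $S'\leq\Pi S\Pi$ \cite[V.2]{Bha}.

The difference $\tr S-\tr S'$ is the logarithm of the ratio of the least values of $N^2$ and $N_0^2$ on monic polynomials of degree $k$. By Lemmas \ref{lem:F}\,(1) and \ref{lem:model}\,(5),
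\begin{equation}\label{eq:top}
\tr(\Pi S\Pi-S')+\langle Sp,p\rangle\leq C\epsilon n\ ,
\end{equation}
and both terms are nonnegative. In particular, $N(Sp)^2\leq\|S\|\langle Sp,p\rangle\leq C\epsilon n^2$.

Let $R=M-W^*W\Pi+WW^*$. By Lemma \ref{lem:F}, $\|R\|\leq C$ and $\Pi R\Pi\leq0$. Hence
$$
\tr(SR)\leq\tr\big(S(R-\Pi R\Pi)\big)\leq C\,N(Sp)\leq C\sqrt\epsilon\,n\ .
$$
Together with \eqref{eq:top}, this gives
$$
\tr(SM)\leq\tr(S'W^*W)-\tr(SWW^*)+C\sqrt\epsilon\,n\ .
$$
Let $(W_{ij})$ be the matrix of $W$ in $N$-orthonormal eigenbases of $S'$ and $S$, with eigenvalues $S'_j$ and $S_i$. The difference of the two traces is
$$
\sum_{i,j}|W_{ij}|^2(S'_j-S_i)\leq\sum_{i,j}|W_{ij}|^2\big(e^{S'_j-S_i}-1\big)=\|W\|_{2,0}^2-\|W\|_2^2\ .
$$
By Lemma \ref{lem:model}\,(4) and the definition of $\delta_n$, the curvature $\Theta$ of $N$ therefore satisfies
\begin{equation}\label{eq:right}
\frac1{n^2}\tr(S\Theta)\leq\tr(SM)\leq\frac m\pi\int_{|w|<r}(U-b_n)\,\d A-\delta_n+C\sqrt\epsilon\,n+o(n)\ .
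\end{equation}
Since $n^2/m^2\to4$, the proposition follows from \eqref{eq:donaldson}, \eqref{eq:left} and \eqref{eq:right}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}\,(1)}
Let $\epsilon\to0$ in Proposition \ref{pro:key}. The functions $U_\epsilon$ are uniformly bounded on $\mc D$, and $U_\epsilon\geq b$. By Lemma \ref{lem:reg}\,(4) and Fatou's lemma,
\begin{equation}\label{eq:final}
\int_{\mc D}(V-b)\big(D(V)-4\big)\vol+\limsup_{n\to\infty}\frac{4\pi}m\int_X\delta_n\,\d A\leq0\ .
\end{equation}
The second term is nonnegative by Lemma \ref{lem:schur}. In the first term, the integrand vanishes on $\{V=\vt\}$ by \eqref{eq:b}. By \eqref{eq:V}, it is nonnegative on $\{V>\vt\}$, and at least $(\lambda-4)(u^\lambda-v)$ on $\{u^\lambda>v\}$. Both terms therefore vanish, and $v\geq u^\lambda$.

Letting $\lambda\to4$, we get $v=u$ from Proposition \ref{pro:lambda} and \eqref{eq:b}. So the whole sequence $v_n$ converges to $u$. By \eqref{eq:norm}, the difference between $v_n-\vt_n$ and $-\frac1n\log s_n^2$ tends to zero locally uniformly. This completes the proof. \qed

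\medskip
The vanishing of the second term of \eqref{eq:final} has a further consequence. Since $b\leq u$ and $u(z,w)=\int\log|w-\zeta|^2\d\mu_z(\zeta)$, formula \eqref{eq:disk} shows that
\begin{equation}\label{eq:W}
\limsup_{n\to\infty}\frac2n\int_X\|W\|_2^2\,\d A\leq\int_Xe\,\d A\ ,\qquad\text{where}\quad e(z)=\int|w|^2\d\mu_z\ .
\end{equation}
This holds for the whole sequence, since the subsequence we started from was arbitrary.

\section{The Distribution of the Higgs Field}

It remains to pass from the resolvent to traces, and to identify the set of limits.

\subsection{Proof of Theorem \ref{thm:main}\,(2)}
The bound on the norms is \eqref{eq:norm}. Put $e_n=\frac1n\|\varphi_n\|_2^2$. The subspace $F'$ is isotropic, so $\tau F'$ is orthogonal to it, and their sum has codimension at most one in $E$. Let $\Pi$ now denote the orthogonal projection of $E$ to $F'$. Since $\tau\varphi=\varphi^*\tau$,
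$$
ne_n\leq\|\varphi\Pi\|_2^2+\|\varphi^*\Pi\|_2^2+C\ .
$$
By \eqref{eq:hitchin}, $\|\varphi\Pi\|_2^2-\|\varphi^*\Pi\|_2^2=n^{-2}\tr(\Pi\Theta_E)$. The integral of this is positive, because $F'$ has positive degree. As $\|\varphi\Pi\|_2\leq\|W\|_2$, we deduce from \eqref{eq:W} that
\begin{equation}\label{eq:energy}
\limsup_{n\to\infty}\int_Xe_n\,\d A\leq\int_Xe\,\d A\ .
\end{equation}

Next, integrating \eqref{eq:bochner} over $X$ and using \eqref{eq:norm}, we find
$$
\int_X\|[\varphi^*,\varphi]\|_2^2\;\sigma^{-1}\,\d A\leq C/n\ .
$$
Pass to a subsequence so that, for almost every $z$, this commutator tends to zero and $v_n(z,\cdot)\to u(z,\cdot)$ in $L^1_{\rm loc}$. Fix such a $z$. Any subsequential limit of the functionals $p\mapsto\frac1n\tr p(\varphi_n,\varphi_n^*)$ is then integration against a compactly supported probability measure $\nu$ on $\mathbb C$.

The norm of the adjugate is the product of the $n-1$ largest singular values. So for $0<\eta<1$,
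$$
v_n\leq\frac1n\tr\log\big((w-\varphi_n)^*(w-\varphi_n)+\eta\big)-\frac{\log\eta}n\ .
$$
Letting $n\to\infty$ and then $\eta\to0$, we see that the logarithmic potential of $\mu_z$ is at most that of $\nu$. Integrating over large disks and using \eqref{eq:disk}, we get $\int|w|^2\d\nu\geq e(z)$, with equality only if $\nu=\mu_z$.

In particular, $\liminf e_n\geq e$ almost everywhere. With \eqref{eq:energy}, this shows that $e_n\to e$ in $L^1$, and so almost everywhere along a further subsequence. Along this subsequence, $\nu=\mu_z$ is the only possible limit for almost every $z$. The theorem follows by dominated convergence. \qed

\subsection{Proof of Corollary \ref{cor:all}}
Every limit has the stated properties by Theorem \ref{thm:obstacle}. Conversely, if $u\in\mc L$ is continuous and $\MA(u)\leq4\vol$, then $u$ solves the obstacle problem for $\vt=u$. By Proposition \ref{pro:approx} below, there are spectral polynomials converging to this $\vt$. \qed

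\appendix
\section*{Appendices}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{\Alph{subsection}}

\subsection{Proof of Lemma \ref{lem:reg}}\label{app:reg}
We follow the gluing method of B{\l}ocki and Ko{\l}odziej \cite{BK}. Cover $X$ by finitely many relatively compact charts. Choose cutoff functions $0\leq\chi_i\leq1$ with compact support in these charts, such that the sets $\{\chi_i=1\}$ cover $X$. Over the $i$-th chart, let $V_i\geq V$ be the convolution of $V$, in the coordinates $(z,w)$, with a radial mollifier of radius $\delta$.

For small $\delta$, we have $V_i=V$ outside a compact subset of the interior of $\mc D$. Since $V$ is bounded, $V_i-V_j\to0$ uniformly on overlaps as $\delta\to0$ \cite{BK}. Choose $\delta<\epsilon$ so that $|V_i-V_j|<\epsilon/4$, and let $V'$ be the regularized maximum, with parameter $\epsilon/4$, of the potentials $V_i+\epsilon\chi_i$. The $i$-th of these plays no role near the boundary of its chart. So $V'$ is smooth, and $V'\geq V+\epsilon$. Outside a compact subset of the interior of $\mc D$, the difference $V'-V$ is a function of $z$ with values in $[\epsilon,2\epsilon]$.

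The complex Hessian of $V'+C\epsilon\log\sigma$ is at least a convex combination of those of the $V_i$. By concavity of $\sqrt{\det}$, the square root of its determinant is at least the minimum of the mollifications of $\sqrt{D(V)}$. These converge to $\sqrt{D(V)}$ almost everywhere.

Finally, let $u_1\in\mc L$ be a smooth radial potential, equal to $\log|w|^2$ outside $\mc D$, with $(u_1)_{w\bar w}>0$ in the interior of $\mc D$. Choose $C_1\geq0$ with $u_1+C_1\geq V$. Then $U=(1-\epsilon)V'+\epsilon(u_1+C_1)$ has the required properties. \qed

\subsection{Approximation by spectral curves}

\begin{proposition}\label{pro:approx}
For every $\vt\in\mc L$ there are spectral polynomials converging to $\vt$.
\end{proposition}

\begin{proof}
Let $\vt$ be pluriharmonic on $\{\rho>R\}$. There $\vt=\log|w|^2+2\Re h$, with $h$ holomorphic and $h=O(|w|^{-2})$. Fix $0<\epsilon<1$ and put
$$
\vt^\epsilon=(1-\epsilon)\vt+\epsilon u_0\ ,\qquad\zeta=we^{(1-\epsilon)h}\ ,\qquad\text{so that}\qquad|\zeta|^2e^{-\vt^\epsilon}=(1+1/\rho)^{-\epsilon}\ .
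$$
On sections of the pullback of $K^n$ to $Y$, use the $L^2$-norm with weight $e^{-n\vt^\epsilon}\vol$. Holomorphic sections of finite norm are polynomials in $w$ of degree at most $n-2$.

Let $\chi$ be a cutoff function which vanishes for $\rho\leq2R$ and equals $1$ for $\rho\geq3R$. The surface $Y$ has trivial canonical bundle and carries a complete K\"ahler metric, and $i\partial\bar\partial\vt^\epsilon\geq\epsilon\theta$. The $L^2$-estimates of \cite{Dem} therefore give $\eta$ with
$$
\bar\partial\eta=\zeta^n\bar\partial\chi\ ,\qquad\|\eta\|^2\leq C_\epsilon\Big(1+\frac1{3R}\Big)^{-\epsilon n}\ .
$$
For a holomorphic section $Q$ of norm one, $P_n=\chi\zeta^n-\eta+e^{-\epsilon n/R}Q$ is a spectral polynomial. The holomorphic function $P_n/\zeta^n-1$ tends to zero in $L^2$ on $\{4R<\rho<6R\}$. By the maximum principle, it tends to zero uniformly on $\{\rho\geq5R\}$. So for large $n$ the spectral curve lies in $\{\rho<5R\}$.

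The $P_n$ have bounded weighted norms on compact sets, so every limit of $\frac1n\log|P_n|^2$ is at most $\vt^\epsilon$. Let $B_n$ be the Bergman kernel, on the diagonal, of our space of holomorphic sections. It satisfies $\frac1n\log B_n\to\vt^\epsilon$ in $L^1_{\rm loc}$ \cite{CM}. This space has dimension $O(n^2)$. Averaging over $Q$ in its unit sphere and using Jensen's formula, we get
$$
\mathbb E\log|P_n|^2\geq\log B_n-2\epsilon n/R-C\log n\ .
$$
Hence $Q$ can be chosen so that, for large $n$, the potential $\frac1n\log|P_n|^2$ is within $O(\epsilon)$ of $\vt$ in $L^1(\{\rho<6R\})$. A diagonal argument in $\epsilon$ completes the proof.
\end{proof}

\end{document}
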